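# The Lapid–Mao conjecture for odd orthogonal groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lapid–Mao conjecture, which is the Ichino–Ikeda formula for Whittaker coefficients, for the split group $\mathrm{SO}_{2n+1}$ in every rank and over every number field. We make no temperedness or Archimedean hypothesis. The main step is a local identity, proved in the same way for all local fields of characteristic zero: we expand in the Whittaker spectrum, apply the functional equation of the Rankin–Selberg integrals, and let the spectral integral collapse to a point. The other step is an exact formula for the Whittaker coefficient of the automorphic descent.

**Contents.** 1. Introduction. 2. Preliminaries. 3. The local identity. 4. The Whittaker coefficient of the descent. 5. Proof of the Lapid–Mao conjecture.

## 1. Introduction

### 1.1 Whittaker coefficients and adjoint $L$-values

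**1.1.1.** Lapid and Mao [LM1], and Sakellaridis and Venkatesh [SV, §18], conjectured an exact relation between the Whittaker coefficient of a cusp form, its Petersson norm and an adjoint $L$-value. We establish it for odd orthogonal groups. We begin with the statement.

**1.1.2.** Let $F$ be a number field with ring of adèles $\mathbb A$, and let $G$ be the split group $\mathrm{SO}_{2n+1}$, $n\ge1$. Let $N$ be a maximal unipotent subgroup and $\psi_N$ a generic character of $[N]=N(F)\backslash N(\mathbb A)$. All adelic groups carry Tamagawa measures. For cusp forms $\varphi,\varphi^\vee$ on $[G]$ put
$$\langle\varphi,\varphi^\vee\rangle=\int_{[G]}\varphi\varphi^\vee,\qquad \mathcal W_\varphi(g)=\int_{[N]}\varphi(ug)\psi_N(u)^{-1}du,$$
and define $\mathcal W^\vee_{\varphi^\vee}$ in the same way with $\psi_N^{-1}$ in place of $\psi_N$.

**1.1.3. Automorphic descent.** Let $\tau=\tau_1\boxplus\dots\boxplus\tau_k$ be an isobaric representation of $\mathrm{GL}_{2n}(\mathbb A)$, where the $\tau_i$ are distinct, unitary and cuspidal, and each $L(s,\tau_i,\wedge^2)$ has a pole at $s=1$. These are exactly the functorial lifts of the generic cuspidal representations of $G(\mathbb A)$ [CKPS, GRS]. The *descent* of $\tau$ is an irreducible generic cuspidal representation $\sigma$ of $G(\mathbb A)$ that lifts to $\tau$. Its construction is recalled in §4.1.

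**1.1.4.** For a finite set $S$ of places containing the Archimedean ones, put $\Delta^S=\prod_{i=1}^n\zeta_F^S(2i)$ and
$$I_S(\varphi,\varphi^\vee)=\int^*_{N(F_S)}\langle\sigma(u)\varphi,\varphi^\vee\rangle\,\psi_N(u)^{-1}du,\qquad \varphi\in\sigma,\ \varphi^\vee\in\bar\sigma .$$
The integral is regularized as in [LM1, §2]; see §2.3.2.

**Theorem 1.1.4.1.** *Let $\sigma$ be the descent of $\tau=\tau_1\boxplus\dots\boxplus\tau_k$. For all sufficiently large $S$, and all $\varphi\in\sigma$ and $\varphi^\vee\in\bar\sigma$ that are unramified outside $S$,*
$$\mathcal W_\varphi(1)\,\mathcal W^\vee_{\varphi^\vee}(1)=2^{-k}\,\frac{\Delta^S}{L^S(1,\tau,\mathrm{Sym}^2)}\;I_S(\varphi,\varphi^\vee).$$

**Remark 1.1.4.2.** This is the conjecture of [LM1] for $\mathrm{SO}_{2n+1}$. There $[G]$ has volume $1$ rather than $2$, so the constant reads $2^{1-k}$. By Arthur's multiplicity formula [Ar], every generic cuspidal representation of $G(\mathbb A)$ is a descent. Our proof does not use [Ar].

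**Remark 1.1.4.3.** The case $n=1$ is classical, and $n=2$ is due to Furusawa and Morimoto [FM2]. The closest result in arbitrary rank concerns metaplectic groups. Lapid and Mao reduced that case to a local identity [LM2] and proved the identity at finite places [LM3]. Ichino, Lapid and Mao proved it for real discrete series [ILM]. Under this Archimedean hypothesis, Furusawa and Morimoto transferred the result to special Bessel periods of tempered representations of odd orthogonal groups [FM1]. For unitary groups, see [BC] and [Mo]. To our knowledge, Theorem 1.1.4.1 was open for every $n\ge3$. We do not treat $\mathrm{Sp}_{2n}$ or $\mathrm{SO}_{2n}$.

### 1.2 The local identity

**1.2.1.** Our starting point is an idea from the proof of the endoscopic Gan–Gross–Prasad conjecture by Beuzart-Plessis, Chaudouard and Zydor [BCZ, §6]. They write a period as an integral of zeta integrals over a continuous spectrum, and continue it in $s$ by the functional equation. As $s$ approaches a pole, the spectral integral collapses to one point and leaves a power of $2$. We apply this to the Whittaker spectrum of $G(F_v)$.

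**1.2.2.** Let $I(\tau_v,s)$ be the representation of $H=\mathrm{SO}_{4n}$ induced from $\tau_v|\det|^s$, and let $M(s)$ be the standard intertwining operator. The Rankin–Selberg integrals for $G\times\mathrm{GL}_{2n}$ pair a Whittaker function on $G(F_v)$ with a transform $Af_s$ of a section $f_s\in I(\tau_v,s)$. Let $\mathrm{pr}_{\sigma_v}$ be the spectral projector onto the Whittaker model of $\sigma_v$. Theorem 3.1.1.1 states that
$$A\big(M(\tfrac12)f_{1/2}\big)=\kappa_v\,\mathrm{pr}_{\sigma_v}\big(Af_{1/2}\big),\tag{1.1}$$
with elementary constants $\kappa_v$ whose product is $1$.

Near the unitary axis, $M(s)$ multiplies the spectral transform of $Af_s$ by a quotient of gamma factors. As $s\to\frac12$, this quotient times the Plancherel measure tends to a Dirac mass of weight exactly one.

Local limits of this kind were first computed by Beuzart-Plessis [BP1]. For discrete series, the link between an identity like (1.1) and formal degrees is due to [ILM], who used it to compute formal degrees. We take their result as an input.

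### 1.3 The Whittaker coefficient of the descent

The descent consists of Bessel coefficients $\mathcal B\xi$ of residual Eisenstein series $\xi$ on $H$. Theorem 4.1.2.1 states that $\mathcal W_{\mathcal B\xi}$ is the same transform $A$, applied to the Whittaker function of the constant term of $\xi$. A related formula underlies the non-vanishing theorem of [GRS], and the metaplectic analogue is in [LM2]. Our proof uses root exchange [GRS] and the deformation of gradings of [GGS, GGKPS]. The final comparison of two Euler products follows the plan of [LM2].

### 1.4 Outline of the paper

Chapter 2 fixes notation and states the local results that we quote. Chapter 3 proves (1.1). Chapter 4 computes the Whittaker coefficient of the descent. Chapter 5 deduces Theorem 1.1.4.1.

## 2. Preliminaries

### 2.1 Groups and characters

**2.1.1.** Let $V$ have basis $v_j$ ($|j|\le n$) and $V'$ have basis $x_i$ ($|i|\le n-1$). Give them the symmetric forms whose only non-zero values on the bases are
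$$(v_j,v_{-j})=(-1)^j,\qquad (x_i,x_{-i})=(-1)^{i+1}.$$
Put $X=V\perp V'$ and $G=\mathrm{SO}(V)\subset H=\mathrm{SO}(X)$.

We identify $\mathfrak h=\mathrm{Lie}\,H$ with $\wedge^2X$ by $(a\wedge a')z=(a',z)a-(a,z)a'$. It carries the invariant form $\langle b,a\wedge a'\rangle=(ba,a')$. Giving $v_j$ degree $j$ and $x_i$ degree $i$ defines a grading of $X$ and of $\mathfrak h$. Let $e\in\mathfrak h_{-1}$ be given by $ev_j=v_{j-1}$ and $ex_i=x_{i-1}$, where vectors with indices out of range are zero.

**2.1.2.** Fix a non-trivial character $\psi$ of $\mathbb A/F$. Let $\mathfrak d$ be the Lie algebra of a unipotent subgroup $D\subset H$, and let $b\in\mathfrak h$ be orthogonal to $[\mathfrak d,\mathfrak d]$. Then $\psi_b(\exp Z)=\psi(\langle b,Z\rangle)$ is a character of $[D]$, and we put
$$\xi^{\mathfrak d,b}(h)=\int_{[D]}\xi(uh)\psi_b(u)^{-1}du .$$

Let $N$, $R$ and $U=NR$ be the groups with Lie algebras
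$$\mathfrak n=(\wedge^2V)_{\ge1},\qquad \mathfrak r=(\wedge^2V')_{\ge1}\oplus(V'_{\ge1}\wedge V),\qquad \mathfrak u=\mathfrak n\oplus\mathfrak r .$$
Then $\psi_e$ is a character of $U$, and $G$ normalizes $R$ and $\psi_e|_R$. Since $G$ is adjoint, we may assume $\psi_N=\psi_e|_N$.

**2.1.3.** Consider the complementary Lagrangian subspaces
$$Y=\langle v_n,\dots,v_1,\ v_0+x_0,\ x_{-1},\dots,x_{1-n}\rangle,\qquad Y^-=\langle v_{-n},\dots,v_{-1},\ v_0-x_0,\ x_1,\dots,x_{n-1}\rangle .$$
Let $P=\mathrm{GL}(Y)U_P$ be the stabilizer of $Y$. The displayed basis identifies $\mathrm{GL}(Y)$ with $\mathrm{GL}_{2n}$. It determines a maximal unipotent subgroup $N_H\subset P$, and coordinates $a=(a_1,\dots,a_{2n})$ on the diagonal torus. The torus of $G$ consists of the elements $t=(t_1,\dots,t_n,1,\dots,1)$.

The group $U\cap P$ lies in $N_H$ and maps onto $N_H/U_P$. Indeed, $N$ fills the first $n+1$ columns of the upper triangular group, and $R\cap P$ fills the last $n-1$. The character $\psi_e$ is trivial on $U\cap U_P=\exp\wedge^2V_{\ge1}$. So it induces a character $\psi_H$ of $N_H$, trivial on $U_P$ and generic on $N_H/U_P$.

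We have $U=(U\cap P)R^-$, where $\mathrm{Lie}\,R^-=V'_{\ge1}\wedge Y^-$. The roots of $R^-$ are the $(a_ia_j)^{-1}$ with $i<j$ and $j\ge n+2$.

Let $f$ be a function on the local or adelic points of $H$ that is left $(N_H,\psi_H)$-equivariant. For $g\in G$ we put
$$Af(g)=\int_{(U\cap P)\backslash U}f(ug)\psi_e(u)^{-1}du=\int_{R^-}f(rg)\psi_e(r)^{-1}dr,\qquad Mf(h)=\int_{U_P}f(\mathbf wuh)\,du .$$
Here $\mathbf w\in H(\mathbb Q)$ is a fixed element that exchanges $Y$ and $Y^-$ and preserves $N_H\cap\mathrm{GL}(Y)$ with its character. The function $Af$ is left $(N,\psi_N)$-equivariant.

### 2.2 Haar measures

Local measures come from rational gauge forms and the self-dual measure on $F_v$. On $G$ we take the gauge form of the Chevalley model, as in [HII]. Their products are the Tamagawa measures. For almost all $v$, the group $G(\mathcal O_v)$ has volume $\prod_{i=1}^n\zeta_v(2i)^{-1}$. We fix standard maximal compact subgroups $K\subset K_H$ of $G$ and $H$.

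### 2.3 Generic representations

**2.3.1.** Until the end of Chapter 3, $F$ is a local field of characteristic zero, and groups are identified with their $F$-points. A *parameter* is a representation of $W_F$, or of $W_F\times\mathrm{SL}_2(\mathbb C)$ if $F$ is $p$-adic. We write $\gamma(s,\phi)$ for $\gamma(s,\phi,\psi)$.

A *datum* consists of a sum $\phi_0$ of $r$ distinct irreducible symplectic parameters, together with irreducible bounded parameters $\rho_1,\dots,\rho_m$, such that
$$\phi_{(z)}=\phi_0\oplus\bigoplus_{j=1}^m\big(\rho_j|\cdot|^{z_j}\oplus\rho_j^\vee|\cdot|^{-z_j}\big),\qquad z\in\mathbb C^m,$$
has dimension $2n$.

Let $\sigma_z$ be the representation of $G$ induced from the representations with parameters $\rho_j|\cdot|^{z_j}$ and from the generic discrete series with parameter $\phi_0$ [JS1, JS2]. Every irreducible generic representation of $G$ is the unique generic direct summand of some $\sigma_z$ [Mu, Vo], and its parameter is then $\phi_{(z)}$.

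Put $|\mathrm{Re}\,z|=\max_j|\mathrm{Re}\,z_j|$. For $|\mathrm{Re}\,z|<\frac12$, the representation $\tau_z$ of $\mathrm{GL}_{2n}$ induced from the constituents of $\phi_{(z)}$ is irreducible, generic and self-dual, with trivial central character.

**2.3.2. Local forms.** For $\varphi\in\sigma_z$ and $\varphi^\vee\in\sigma_z^\vee$, the Jacquet integrals give Whittaker functions $W_\varphi$ and $W^\vee_{\varphi^\vee}$, for $\psi_N$ and $\psi_N^{-1}$ respectively. They are entire in $z$ on flat sections, and are not identically zero for any $z$. They can be normalized, independently of $z$, so that
$$\int_N^*\langle\sigma_z(u)\varphi,\varphi^\vee\rangle\psi_N(u)^{-1}du=W_\varphi(1)W^\vee_{\varphi^\vee}(1).\tag{2.1}$$
This is [LM1, §2]. For Archimedean $F$ and non-tempered $\sigma_z$, it is the definition of the left side.

For a $K$-finite, left $(N,\psi_N)$-equivariant function $\Phi$ on $G$, we put
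$$\mathrm{pr}_{\sigma_z}\Phi=\sum_\varphi\Big(\int_{N\backslash G}\Phi\,W^\vee_{\varphi^\vee}\Big)W_\varphi\tag{2.2}$$
when the integrals converge. Here $\varphi$ and $\varphi^\vee$ run over dual bases adapted to the $K$-types, so the sum is finite. It depends only on the generic summand of $\sigma_z$.

### 2.4 Spaces of functions

**2.4.1.** Let $\delta_G$ and $\delta_H$ be the modular characters of the Borel subgroups. For $\beta\in\mathbb R$, let $\mathcal C_\beta$ be the space of smooth left $(N,\psi_N)$-equivariant functions on $G$ which satisfy, together with all right derivatives,
$$|\Phi(tk)|\ll_B\delta_G^{1/2}(t)\,|t_1\cdots t_n|^\beta\prod_{\alpha\ \mathrm{simple}}(1+|\alpha(t)|)^{-B}\qquad\text{for every }B>0 .$$
Define $\mathcal C^\vee_\beta$ likewise with $\psi_N^{-1}$. Integration over $N\backslash G$ pairs $\mathcal C_\beta$ with $\mathcal C^\vee_{\beta'}$ when $\beta+\beta'>0$.

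For $\nu\in\mathbb R^{2n}$, let $\Xi_\nu(uak)=\delta_H^{1/2}(a)\prod|a_i|^{\nu_i}$ be the spherical section on $H$. For $c\in\mathbb R$ and $\theta>0$, let $\mathcal F_{c,\theta}$ be the space of smooth left $(N_H,\psi_H)$-equivariant functions whose right derivatives are all $\ll\Xi_{\nu(c,\theta)}$. Here $\nu(c,\theta)$ has $n$ entries $c-\theta$ followed by $n$ entries $c+\theta$.

We will use a standard principle. Suppose an equivariant function and its derivatives are bounded by a character of the torus. Then the bound improves by the factor $(1+|\alpha|)^{-B}$, for every $B$ and every simple root $\alpha$ on which the equivariance character is non-trivial. This follows by differentiating along the root subgroup, or from the support of the function when $F$ is $p$-adic.

**2.4.2.** Let $I(\tau_z,s)$ be the space of $K_H$-finite vectors of $\mathrm{Ind}_P^H(\tau_z|\det|^s)$. Through the Whittaker model of $\tau_z$, we realize it as a space of $(N_H,\psi_H)$-equivariant functions on $H$. Flat sections give holomorphic families $f_{z,s}$. The usual estimates for Whittaker functions [BP2, §2] give
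$$W^\vee_{\varphi^\vee}\in\mathcal C^\vee_{-\theta},\qquad f_{z,s}\in\mathcal F_{\mathrm{Re}\,s,\theta}\qquad\text{if }|\mathrm{Re}\,z|<\theta,\tag{2.3}$$
locally uniformly in $z$ and $s$. The integral $M$ continues meromorphically to $M(s):I(\tau_z,s)\to I(\tau_z,-s)$.

**2.4.3. The Plancherel formula.** Let $\mathrm{Temp}$ be the space of isomorphism classes of the $\sigma_{ix}$, for all data and all $x\in\mathbb R^m$. Write $\phi_\pi$ for the parameter of $\pi\in\mathrm{Temp}$. Let $\mathcal R$ be the space of continuous functions on $\mathrm{Temp}$ that are supported on finitely many components ($F$ $p$-adic), or decrease faster than any power of the infinitesimal character ($F$ Archimedean). Let $\mu$ be the Plancherel measure of $G$, restricted to $\mathrm{Temp}$.

**Theorem 2.4.3.1.**

1. *Let $\beta>0$ and $g\in G$. On functions with given $K$-types, $\Phi\mapsto(\pi\mapsto\mathrm{pr}_\pi\Phi(g))$ is a continuous map from $\mathcal C_\beta$ to $\mathcal R$, and*
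$$\Phi(g)=\int_{\mathrm{Temp}}\mathrm{pr}_\pi\Phi(g)\,d\mu(\pi).$$
2. *On any open subset of $\mathbb R^m$ on which $x\mapsto\sigma_{ix}$ is injective,*
$$d\mu=2^{-r}\,\Big|\lim_{\epsilon\to0}\epsilon^{-m}\gamma(\epsilon,\mathrm{Sym}^2\phi_{(ix)})\Big|\,\frac{dx}{(2\pi)^m}.$$

Part 1 is the Whittaker–Plancherel formula. We use the version of [BP1, §2.14], which expands the Whittaker kernel of a test function $h\in C_c^\infty(G)$ with coefficients rapidly decreasing in $\pi$. To deduce part 1, write $\Phi$ as a finite sum of right convolutions of elements of $\mathcal C_\beta$ with test functions, by the Dixmier–Malliavin theorem. Continuity then follows from the uniform boundedness principle.

Part 2 is the Hiraga–Ichino–Ikeda formula on the generic spectrum. It is the product of the formal degree on the Levi subgroup and Shahidi's formula for Harish-Chandra's $\mu$-function [Sh1, Sh2]; see [BP1, §2.13]. The formal degrees are given in [HII] for general linear groups and real groups, and in [ILM] for generic discrete series of $p$-adic odd orthogonal groups. Shahidi's factors agree with those of the parameters by [JS2, CST].

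### 2.5 Local Rankin–Selberg integrals

**2.5.1.** The following lemma is proved in §3.4.

**Lemma 2.5.1.1.**

1. *Let $L\ge0$ and $c+L>0$. The integral $A$ converges absolutely on $\mathcal F_{c,\theta}$ and maps it continuously to $\mathcal C_\beta$, where $\beta=\frac12+c-\theta-(n-1)L$.*
2. *If $c>\theta$, the integral $M$ converges absolutely on $\mathcal F_{c,\theta}$ and maps it continuously to $\mathcal F_{-c,\theta}$.*
3. *If all data are unramified and $f^\circ_s$ is the spherical section with $f_s^\circ(1)=1$, then $f^\circ_s|_{R^-}$ is the characteristic function of $R^-(\mathcal O)$.*

Taking $L$ large in part 1 shows that $Af_s$ is defined, and entire, for all $s$.

**2.5.2.** Let $\pi$ be an irreducible generic representation of $G$, let $W^\vee$ lie in its $\psi_N^{-1}$-Whittaker model, and let $f_s\in I(\tau_z,s)$. Put $Z(W^\vee,f_s)=\int_{N\backslash G}W^\vee\,Af_s$.

**Theorem 2.5.2.1** (Soudry [So1, So2, So3]; see also [Ka]). *The integrals $Z(W^\vee,f_s)$ converge for $\mathrm{Re}\,s\gg0$, continue meromorphically, and are not all zero. They satisfy*
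$$Z(W^\vee,M(s)f_s)=\kappa(s)\,\frac{\gamma(s+\frac12,\phi_\pi\otimes\phi_{(z)})}{\gamma(2s,\wedge^2\phi_{(z)})}\,Z(W^\vee,f_s),$$
*where $\kappa(s)$ is a non-zero exponential function independent of $\pi$ and $\tau_z$. For normalized unramified data, and with $K$ of volume $1$, the integral equals $L(s+\frac12,\phi_\pi\otimes\phi_{(z)})/L(2s+1,\wedge^2\phi_{(z)})$.*

The function $\kappa$ records the choices of $\mathbf w$, of the forms and of the measures. In the references it also depends on the central character of $\tau_z$, which is trivial here. We will not need its value.

## 3. The local identity

This chapter proves (1.1). We first compute a limit of measures on the tempered spectrum, and then apply it to the spectral expansion of $A(M(s)f_s)$.

### 3.1 Statement of the main result

**3.1.1.** Fix a datum.

**Theorem 3.1.1.1.** *Let $|\mathrm{Re}\,z|<\frac12$ and $f\in I(\tau_z,\frac12)$. Then*
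$$A(Mf)=\kappa(\tfrac12)\,\mathrm{pr}_{\sigma_z}(Af).$$

Both sides are given by convergent integrals. Indeed, choose $|\mathrm{Re}\,z|<\theta<\frac12$. By (2.3) and Lemma 2.5.1.1 we have $Mf\in\mathcal F_{-1/2,\theta}$. Taking $L=0$ in that lemma gives $Af\in\mathcal C_{1-\theta}$, and this space pairs with $\mathcal C^\vee_{-\theta}$.

### 3.2 A limit formula

**3.2.1.** Let $\phi$ be a bounded, multiplicity-free symplectic parameter of dimension $2n$. Write
$$\phi=\delta_1\oplus\dots\oplus\delta_r\oplus\bigoplus_{j=1}^m(\rho_j\oplus\rho_j^\vee),$$
with the $\delta_i$ symplectic and the $\rho_j$ not self-dual. Let $\sigma_\phi\in\mathrm{Temp}$ be the point with this parameter. We write $\gamma^*$ for the leading Taylor coefficient of a gamma factor at $s=0$.

**Lemma 3.2.1.1.** *We have $\gamma^*(\mathrm{Sym}^2\phi)>0$.*

*Proof.* The $L$-factor of a bounded self-dual parameter is positive on the positive real axis. So it suffices to show that the root number of $\mathrm{Sym}^2\phi$ is $1$.

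For an orthogonal parameter $\bigoplus_aV_a\otimes\mathrm{Sym}^{a-1}$, the group $\mathrm{SL}_2$ contributes $\prod_a\det(-\mathrm{Frob}\,|\,V_a^{\rm inertia})^{a-1}$ to the root number. Each factor is $1$: for odd $a$ it is an even power of $\pm1$, and for even $a$ the space $V_a$ is symplectic. We may therefore restrict to $W_F$.

The representation $\mathrm{Sym}^2\phi$ factors through the simply connected group $\mathrm{Sp}_{2n}(\mathbb C)$. Hence it has trivial determinant and lifts to the spin group. By Deligne's theorem on orthogonal root numbers [De], its root number is $1$. ∎

**3.2.2.** For small $\epsilon>0$, define a measure on $\mathrm{Temp}$ by
$$d\mu_\epsilon(\pi)=\frac{\gamma(2\epsilon,\wedge^2\phi)}{\gamma(\epsilon,\phi_\pi\otimes\phi)}\,d\mu(\pi).$$

**Proposition 3.2.2.1.** *If $h_\epsilon\to h_0$ in $\mathcal R$ as $\epsilon\to0^+$, then $\int h_\epsilon\,d\mu_\epsilon\to h_0(\sigma_\phi)$.*

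*Proof.* In the Archimedean case, all estimates below hold up to a factor polynomial in the infinitesimal character of $\pi$. In the $p$-adic case they hold up to a constant on each component. Such factors are absorbed by $h_\epsilon$.

*Size of the gamma factors.* For irreducible bounded parameters $\alpha,\alpha'$, put
$$d(\alpha,\alpha')=\min\big(1,\ \inf\{|x|:\alpha'\simeq\alpha|\cdot|^{ix}\}\big).$$
The parameter $\alpha'\otimes\alpha^\vee$ contains $|\cdot|^{ix}$ exactly when $\alpha'\simeq\alpha|\cdot|^{ix}$, and then only once. The explicit $L$-factors and Stirling's formula give
$$|\gamma(\epsilon,\alpha'\otimes\alpha^\vee)|\asymp\epsilon+d(\alpha,\alpha'),\qquad 0\le\epsilon\le\tfrac14 .\tag{3.1}$$
Also, $\gamma(s,\wedge^2\phi)$ vanishes to order $r+m$ at $0$, and $\gamma(s,\mathrm{Sym}^2\phi)$ vanishes to order $m$.

*Decomposition of the spectrum.* Let $\Sigma=\{\delta_1,\dots,\delta_r,\rho_1,\dots,\rho_m\}$. Fix a small $\eta>0$. We require that the constituents of $\phi$ be more than $2\eta$ apart, and that none be within $\eta$ of a self-dual parameter other than itself.

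Write $\phi_\pi=\phi_0'\oplus\bigoplus_l(\rho_l'\oplus\rho_l'^\vee)$. For $\alpha\in\Sigma$, let $L_\alpha$ be the set of $l$ such that $\rho'_l$ or its dual is within $\eta$ of $\alpha$. These sets are disjoint, and prescribing them cuts each component into finitely many regions. On one region, after replacing some $\rho'_l$ by their duals, we have coordinates
$$\rho'_l=\alpha|\cdot|^{ix_l},\qquad |x_l|<\eta\qquad(l\in L_\alpha).$$

Put $n_\alpha=1$ if $\alpha\subset\phi_0'$, and $n_\alpha=0$ otherwise. By (3.1),
$$|\gamma(\epsilon,\phi_\pi\otimes\phi)|\gg\prod_{\alpha\in\Sigma}\epsilon^{n_\alpha}\prod_{l\in L_\alpha}(\epsilon^2+x_l^2).$$
The parameter $\mathrm{Sym}^2\phi_\pi$ contains $\rho_l'\otimes\rho_{l'}'^\vee$ for $l\ne l'$, and it contains $\phi_0'\otimes(\rho'_l\oplus\rho_l'^\vee)$. Theorem 2.4.3.1(2) and (3.1) therefore bound the density of $\mu_\epsilon$ by $\prod_{\alpha\in\Sigma}b_\alpha$, where
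$$b_\alpha=\epsilon^{1-n_\alpha}\prod_{l\in L_\alpha}\frac{x_l^{2n_\alpha}}{\epsilon^2+x_l^2}\ \prod_{\substack{l<l'\\ l,l'\in L_\alpha}}(x_l-x_{l'})^2 .$$
There are three cases.

- If $n_\alpha=1$, then $b_\alpha\le1$.
- If $n_\alpha=0$ and $L_\alpha\neq\emptyset$, choose $l_0\in L_\alpha$ with $|x_{l_0}|$ minimal. Then $(x_l-x_{l_0})^2\le4x_l^2$, so $b_\alpha\ll\epsilon/(\epsilon^2+x_{l_0}^2)$. The integral of $b_\alpha$ is bounded independently of $\epsilon$.
- If $n_\alpha=0$ and $L_\alpha=\emptyset$, then $b_\alpha=\epsilon$.

So the regions where the third case occurs for some $\alpha$ contribute $O(\epsilon)$ in total.

*The main region.* Suppose the third case never occurs. Since $\dim\phi_\pi=\dim\phi$, we must have $\phi_0'=\bigoplus\delta_i$, each $L_{\delta_i}$ empty, and each $L_{\rho_j}$ a singleton. This region is the neighbourhood $\{|x_j|<\eta\}$ of $\sigma_\phi$. On it,
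$$d\mu_\epsilon=\frac{(2\epsilon)^{r+m}}{\epsilon^r\prod_j(\epsilon^2+x_j^2)}\cdot\frac{u(\epsilon,x)\,dx}{2^r(2\pi)^m}=u(\epsilon,x)\prod_{j=1}^m\frac{\epsilon\,dx_j}{\pi(\epsilon^2+x_j^2)},$$
where $u$ is continuous up to $\epsilon=0$. Since $\phi\otimes\phi=\wedge^2\phi\oplus\mathrm{Sym}^2\phi$, Lemma 3.2.1.1 gives
$$u(0,0)=\frac{\gamma^*(\wedge^2\phi)\,|\gamma^*(\mathrm{Sym}^2\phi)|}{\gamma^*(\phi\otimes\phi)}=1 .$$
The remaining product of Poisson kernels tends to the Dirac mass at $x=0$. ∎

### 3.3 Proof of Theorem 3.1.1.1

**3.3.1.** First let $z\in i\mathbb R^m$ be such that $\phi=\phi_{(z)}$ is multiplicity-free. Let $f_s$ be the flat section with $f_{1/2}=f$, and fix $g\in G$.

Apply Lemma 2.5.1.1 with $L=1/(2n)$ and $\theta$ small. It shows that, locally on $\mathrm{Re}\,s>-1/(2n)$, the map $s\mapsto Af_s$ is holomorphic with values in some $\mathcal C_\beta$ with $\beta>0$. So
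$$h(s,\pi)=\mathrm{pr}_\pi(Af_s)(g)$$
is holomorphic on this half-plane with values in $\mathcal R$.

Let $s\in i\mathbb R$ avoid the poles of $M(s)$ and of $\gamma(2s,\wedge^2\phi)^{-1}$. Then $M(s)f_s\in I(\tau_z,-s)$, so $A(M(s)f_s)$ also lies in some $\mathcal C_\beta$ with $\beta>0$. The coefficients in (2.2) are Rankin–Selberg integrals, and here they converge for both $f_s$ and $M(s)f_s$. Theorems 2.4.3.1(1) and 2.5.2.1 give
$$A(M(s)f_s)(g)=\frac{\kappa(s)}{\gamma(2s,\wedge^2\phi)}\int_{\mathrm{Temp}}\gamma(s+\tfrac12,\phi_\pi\otimes\phi)\,h(s,\pi)\,d\mu(\pi).\tag{3.2}$$

For $-1/(2n)<\mathrm{Re}\,s<\frac12$, the gamma factor under the integral is holomorphic, and has at most polynomial growth in $\pi$, locally uniformly in $s$. Hence the integral is holomorphic on this strip. The left side is meromorphic, so (3.2) holds on the whole strip.

Put $s=\frac12-\epsilon$. The parameters $\phi_\pi\otimes\phi$ and $\wedge^2\phi$ are self-dual with trivial determinant, so each satisfies $\gamma(1-s)=\gamma(s)^{-1}$. Thus (3.2) becomes
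$$A(M(s)f_s)(g)=\kappa(s)\int h(\tfrac12-\epsilon,\pi)\,d\mu_\epsilon(\pi).$$
Let $\epsilon\to0^+$. The left side tends to $A(Mf)(g)$ by Lemma 2.5.1.1. The right side tends to $\kappa(\frac12)\,\mathrm{pr}_{\sigma_z}(Af)(g)$ by Proposition 3.2.2.1. This proves the theorem for these $z$.

**3.3.2.** In general, place $f$ in a flat family $f_{z,1/2}$. The bounds following Theorem 3.1.1.1 are locally uniform in $z$, and the sum (2.2) runs over a fixed finite set of flat sections. So both sides of the theorem, evaluated at $g$, are holomorphic on the tube $|\mathrm{Re}\,z|<\frac12$. By §3.3.1 they agree on a dense open subset of $i\mathbb R^m$. Hence they agree everywhere. ∎

### 3.4 Convergence of the integrals

We prove Lemma 2.5.1.1. Let $\ell\in\mathbb R^{2n}$ have $n+1$ entries $1-n$ followed by $n-1$ entries $n+1$. Then $-\ell$ is a non-negative combination of the simple roots of $\mathrm{GL}_{2n}$. By the principle of §2.4.1, every $f\in\mathcal F_{c,\theta}$ satisfies
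$$|f|\ll\Xi_\nu,\qquad \nu=\nu(c,\theta)+L\ell,$$
for each $L\ge0$. We have $\nu_i+\nu_j\ge2(c+L)$ for $i<j$ and $j\ge n+2$.

The roots $a_ia_j$ with $i<j$ and $j\ge n+2$ are exactly the positive roots that are negative on the regular vector
$$(n,\,n-1,\dots,0,\,-n-1,\,-n-2,\dots,1-2n).$$
So they form the inversion set of a Weyl element. By the Gindikin–Karpelev formula, $\int_{R^-}\Xi_\nu$ converges when $c+L>0$.

Conjugation by $t$ scales the measure on $R^-$ by $|t_1\cdots t_n|^{1-n}$. We also have $\delta_H^{1/2}(t)=\prod|t_i|^{2n-i}$ and $\delta_G^{1/2}(t)=\prod|t_i|^{n-i+1/2}$. Hence
$$|Af(tk)|\ll\int_{R^-}\Xi_\nu(rt)\,dr\ll\delta_G^{1/2}(t)\prod_{i\le n}|t_i|^{\nu_i+1/2},$$
and $\nu_i+\frac12=\beta$ for $i\le n$. The same bound holds for all derivatives. A second use of the principle proves part 1.

If $c>\theta$, all entries of $\nu(c,\theta)$ are positive. Then $M\Xi_{\nu(c,\theta)}$ converges, and it is a multiple of $\Xi_{\nu(-c,\theta)}$. This proves part 2.

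For part 3 we may assume $n\ge2$. A spherical Whittaker function is supported in the dominant cone. So $|f_s^\circ|\le C\,\Xi_\nu$ with $C$ independent of $L$. As $L\to\infty$,
$$\int_{R^-}\Xi_\nu=\prod_{i<j,\ j\ge n+2}\frac{1-q^{-1-\nu_i-\nu_j}}{1-q^{-\nu_i-\nu_j}}\longrightarrow1=\int_{R^-(\mathcal O)}\Xi_\nu .$$
Hence $f_s^\circ$ vanishes on $R^-\smallsetminus R^-(\mathcal O)$. ∎

## 4. The Whittaker coefficient of the descent

We return to a number field $F$, with $\tau$ as in §1.1.3. The aim of this chapter is to show that the Whittaker coefficient of the descent is the Euler product of the local transforms $A\circ M$.

### 4.1 Statement of the main result

**4.1.1.** We realize $\tau$ by Eisenstein series on $\mathrm{GL}_{2n}$. Let $\mathbf f_s$ be a flat $K_H$-finite section of $\mathrm{Ind}_{P(\mathbb A)}^{H(\mathbb A)}(\tau|\det|^s)$, and let $E(\mathbf f_s)$ be its Eisenstein series. Taking the $(N_H,\psi_H)$-coefficient identifies $\mathbf f_s$ with an element $f_s\in\bigotimes_vI(\tau_v,s)$, and commutes with the intertwining operators.

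We recall three facts from descent theory. The first two are in [GRS, Chapters 2 and 3], completed by [JS1, JS2]. The third is in [So1] and [GRS, Chapter 10].

- **(D1)** The limit $\xi_f=\lim_{s\to1/2}(s-\frac12)^kE(\mathbf f_s)$ exists. It is determined by its constant term along $P$, which is $\lim_{s\to1/2}(s-\frac12)^kM(s)\mathbf f_s$. The other terms of the constant term correspond to proper subsets $J\subset\{1,\dots,k\}$ and have poles of order at most $|J|$.
- **(D2)** Put $\mathcal B\xi=\xi^{\mathfrak r,e}|_{G(\mathbb A)}$. The forms $\mathcal B\xi_f$ generate an irreducible generic cuspidal representation $\sigma$, the descent of $\tau$. At every place $v$, the representations $\sigma_v$ and $\tau_v$ have the same parameter.
- **(D3)** For $\varphi^\vee\in\bar\sigma$ and $\mathrm{Re}\,s\gg0$,
$$\langle\mathcal BE(\mathbf f_s),\varphi^\vee\rangle=\int_{N(\mathbb A)\backslash G(\mathbb A)}\mathcal W^\vee_{\varphi^\vee}\,Af_s .$$

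**4.1.2.** Let $\mathcal E$ be the space of the forms $\xi_f$. For $\xi\in\mathcal E$, let $\xi_\circ$ be its $(N_H,\psi_H)$-coefficient. By (D1), $\xi_\circ$ lies in $\bigotimes_vI(\tau_v,-\frac12)$. So the adelic integral $A\xi_\circ$ converges absolutely, by parts 1 and 3 of Lemma 2.5.1.1.

**Theorem 4.1.2.1.** *For all $\xi\in\mathcal E$ we have $\mathcal W_{\mathcal B\xi}=A\xi_\circ$.*

### 4.2 Root exchange and vanishing of coefficients

**4.2.1.** We use root exchange in the following form.

**Lemma 4.2.1.1** ([GRS, Lemma 7.1]). *Let $\mathfrak d=\mathfrak c\oplus\mathfrak x\oplus\mathfrak y$ be the Lie algebra of a unipotent subgroup, with $\mathfrak x$ and $\mathfrak y$ abelian and $[\mathfrak d,\mathfrak d]\subset\mathfrak c$. Let $b$ be orthogonal to $\mathfrak x$, $\mathfrak y$ and $[\mathfrak d,\mathfrak c]$. Suppose that $\langle b,[\cdot,\cdot]\rangle$ is a perfect pairing on $\mathfrak x\times\mathfrak y$. Then for every automorphic form $\xi$,*
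$$\xi^{\mathfrak c+\mathfrak y,b}(h)=\int_{\exp\mathfrak y(\mathbb A)}\xi^{\mathfrak c+\mathfrak x,b}(yh)\,dy .$$

**4.2.2.** Let $e'\in\mathfrak h_{-1}$ send $v_n$ to $x_{n-1}$, send $x_{1-n}$ to $-v_{-n}$, and kill the other basis vectors. Among the wedge products of basis vectors, it pairs non-trivially only with $x_{1-n}\wedge v_n$. For $a\in F$ put $e_a=e+ae'$.

The element $e_1$ preserves the complementary graded Lagrangians
$$Y_1=\langle v_n,\ v_i+x_i\ (|i|<n)\rangle,\qquad Y_2=\langle v_{-n},\ v_i-x_i\ (|i|<n)\rangle,$$
and it is regular nilpotent on each. Let $P_1$ be the stabilizer of $Y_1$. Let $N_1\subset P_1$ be the maximal unipotent subgroup with Lie algebra $\mathfrak n_1=(Y_1\wedge Y_2)_{\ge1}\oplus\wedge^2Y_1$.

**Lemma 4.2.2.1.**

1. *The projection to $\mathfrak h/\mathfrak p_1$ maps $\mathfrak u_{\ge1}$ onto $(\mathfrak h/\mathfrak p_1)_{\ge1}$, and is injective on $\mathfrak u_{\le0}$.*
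2. *There is $u_0\in R(F)$ such that $P_1=u_0Pu_0^{-1}$ and $\xi^{\mathfrak n_1,e_1}(h)=\xi_\circ(u_0^{-1}h)$.*

*Proof.* We have $\mathfrak h/\mathfrak p_1=\wedge^2(X/Y_1)$, and $X/Y_1$ has basis $\bar v_j$ with $-n\le j<n$. The projection sends $x_p\wedge v_q$ to $-\bar v_p\wedge\bar v_q$. The elements $x_p\wedge v_q$ with $p>0$ lie in $\mathfrak u$, and those with $p+q\le0$ span $\mathfrak u_{\le0}$. This gives part 1. It follows that $\mathfrak u\cap\mathfrak p_1\subset\mathfrak h_{\ge1}\cap\mathfrak p_1\subset\mathfrak n_1$.

The Lagrangians $Y$ and $Y_1$ both meet $V'_{\ge1}$ trivially, and they induce the same Lagrangian in $(V'_{\ge1})^\perp/V'_{\ge1}$. So they are conjugate by an element $u_0$ of the unipotent radical of the stabilizer of $V'_{\ge1}$. This radical is contained in $R$.

By §2.1.3, $u_0N_Hu_0^{-1}=U_{P_1}(U\cap P_1)$. This group is contained in $N_1$, so it equals $N_1$. The conjugate of $\psi_H$ and the character $\psi_{e_1}$ are both trivial on $U_{P_1}$, and both equal $\psi_e$ on $U\cap P_1$. This gives part 2. ∎

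**4.2.3.** Let $\mathbf O$ be the geometric $H$-orbit of $e_1$. It has Jordan type $(2n,2n)$ and dimension $\dim H-4n$.

**Lemma 4.2.3.1.** *If $\xi^{\mathfrak d,b}\ne0$ for some $\xi\in\mathcal E$, then $b+\mathfrak d^\perp$ meets $\overline{\mathbf O}$.*

*Proof.* Choose a finite place $v$ at which $\tau$ is unramified. By (D1), $\mathcal E$ is isotypic under $H(F_v)$, and its type is the spherical Langlands quotient of $I(\tau_v,\frac12)$. The parameter of $\tau_v$ has the form $\bigoplus_{i=1}^n(\chi_i\oplus\chi_i^{-1})$. Comparing Satake parameters shows that this quotient is a constituent of a representation induced from a character of a parabolic subgroup $Q$ with Levi factor $\mathrm{GL}_2^n$.

Twisted Jacquet functors are exact. By the localization principle [BZ, §6], the character $\psi_b$ must therefore be trivial on $D\cap Q'$ for some conjugate $Q'$ of $Q$. Then
$$b\in(\mathfrak d\cap\mathfrak q')^\perp=\mathfrak d^\perp+\mathrm{Lie}\,U_{Q'} .$$
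This proves the lemma with the Richardson orbit $\mathbf O_Q$ in place of $\mathbf O$.

Apply this to $\xi^{\mathfrak n_1,e_1}$, which is non-zero for some $\xi$ by (D1) and Lemma 4.2.2.1. Conjugation by a cocharacter, combined with scaling, contracts $e_1+\mathfrak n_1^\perp$ to $e_1$. Hence $e_1\in\overline{\mathbf O_Q}$. Since $\dim\mathbf O_Q=\dim H-4n$, we get $\mathbf O_Q=\mathbf O$. ∎

### 4.3 Proof of Theorem 4.1.2.1

By definition, $\mathcal W_{\mathcal B\xi}$ is the restriction of $\xi^{\mathfrak u,e}$ to $G(\mathbb A)$. We deform $\mathfrak u$ first into $\mathfrak h_{\ge1}$, and then into $\mathfrak n_1$.

**4.3.1. First exchanges.** Put $m_{p,q}=x_p\wedge v_q$. For $i=0,\dots,n-2$, and for each $i$ in the order $q=n,n-1,\dots,i+1$, we remove $m_{i+1,-q}$ and add $m_{-i,q}$.

We check the hypotheses of Lemma 4.2.1.1, with $b=e$, $\mathfrak x=Fm_{-i,q}$ and $\mathfrak y=Fm_{i+1,-q}$. At this step $\mathfrak d$ is spanned by $(\wedge^2V\oplus\wedge^2V')_{\ge1}$ and by the $m_{p,q'}$ in the following list:

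- $p>i+1$, with any $q'$;
- $p=i+1$ and $q'\ge-q$;
- $-i<p\le i$ and $p+q'\ge1$;
- $p=-i$ and $q'\ge q$.

This set of indices is stable under increasing either coordinate, and the two exchanged indices are minimal in it. The brackets are
$$[m_{p,q'},m_{p'',q''}]=\pm\delta_{p,-p''}\,v_{q'}\wedge v_{q''}\pm\delta_{q',-q''}\,x_p\wedge x_{p''} .$$
For indices in the list, these have degree at least $2$, with one exception. The exception is $[m_{i+1,-q},m_{-i,q}]=\pm x_{i+1}\wedge x_{-i}$, which pairs non-trivially with $e$. So the lemma applies.

The removed vectors span the abelian algebra $\mathfrak u_{\le0}$. We obtain
$$\xi^{\mathfrak u,e}(h)=\int_{\exp\mathfrak u_{\le0}(\mathbb A)}\xi^{\mathfrak u',e}(rh)\,dr,\tag{4.1}$$
where $\mathfrak u'$ is spanned by all basis vectors of $\mathfrak h_{\ge1}$ except $m_{1-n,n}$.

**4.3.2. A Fourier expansion.** Expanding along the missing vector gives
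$$\xi^{\mathfrak u',e}=\sum_{a\in F}\xi^{\mathfrak h_{\ge1},e_a}.$$
If the term of index $a$ is non-zero, then Lemma 4.2.3.1 and contraction along the grading give $e_a\in\overline{\mathbf O}$.

We have $e_a^{2n}v_n=(1-a^2)v_{-n}$, whereas $x^{2n}=0$ for $x\in\overline{\mathbf O}$. So $a=\pm1$.

The element $e_{-1}$ is conjugate to $e_1$ by $1_V\oplus(-1_{V'})$, which has determinant $-1$. The partition $(2n,2n)$ is very even, so $e_{-1}$ lies in an $H$-orbit different from $\mathbf O$ and of the same dimension. Hence $e_{-1}\notin\overline{\mathbf O}$, and
$$\xi^{\mathfrak u',e}=\xi^{\mathfrak h_{\ge1},e_1}.\tag{4.2}$$

**4.3.3. Deforming the grading.** For $t\ge0$, define the *$t$-grading* of $\mathfrak h$ by adding $t$ to the degrees on $\wedge^2Y_1$ and subtracting $t$ on $\wedge^2Y_2$. The element $e_1$ has degree $-1$ for every $t$. For an integer $j\ge0$, let $\mathfrak d_j$ be the part of $\mathfrak h$ of $j$-degree at least $1$. Then $\mathfrak d_0=\mathfrak h_{\ge1}$, and $\mathfrak d_j=\mathfrak n_1$ for large $j$.

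To pass from $\mathfrak d_j$ to $\mathfrak d_{j+1}$, one removes $\mathfrak y=(\wedge^2Y_2)_{j+1}$ and adds $\mathfrak z=(\wedge^2Y_1)_{-j}$. The space $\wedge^2Y_1$ is an $\mathfrak{sl}_2$-module with lowering operator $\mathrm{ad}\,e_1$, and its degrees are centred at $1$. So the map
$$\mathrm{ad}\,e_1:\mathfrak z\to(\wedge^2Y_1)_{-j-1}\simeq\mathfrak y^*$$
is onto. Write $\mathfrak z=\mathfrak z^0\oplus\mathfrak x$, where $\mathfrak z^0$ is its kernel.

Expand $\xi^{\mathfrak d_j,e_1}$ along $\mathfrak z^0$. The terms are the $\xi^{\mathfrak d_j+\mathfrak z^0,\,e_1+b}$, with $b\in(\wedge^2Y_2)_j$ taken modulo the orthogonal of $\mathfrak z^0$. We claim that only the trivial class contributes. The argument follows [GGKPS].

Suppose that a term is non-zero. By Lemma 4.2.3.1, there is $x\in\overline{\mathbf O}$ such that $x-e_1$ has $j$-degree at least $0$, and whose component $b'$ in $(\wedge^2Y_2)_j$ agrees with $b$ on $\mathfrak z^0$. In the $(j+\frac12)$-grading, $e_1$ has degree $-1$ and $b'$ has degree $-\frac12$. All other components of $x$ have degree at least $0$.

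Conjugating and scaling $x$ thus gives a curve $e_1+\lambda b'+O(\lambda^2)$ in $\overline{\mathbf O}$. Since $\mathbf O$ is open in its closure, $b'$ lies in the tangent space $[\mathfrak h,e_1]$. So $b'$ is orthogonal to the centralizer of $e_1$, which contains $\mathfrak z^0$. This proves the claim.

Lemma 4.2.1.1 now applies to $\mathfrak d=\mathfrak d_j\oplus\mathfrak z$ and $\mathfrak c=(\mathfrak d_j\cap\mathfrak d_{j+1})\oplus\mathfrak z^0$, and it exchanges $\mathfrak y$ for $\mathfrak x$. By induction on $j$,
$$\xi^{\mathfrak h_{\ge1},e_1}(h)=\int_{\exp(\wedge^2Y_2)_{\ge1}(\mathbb A)}\xi^{\mathfrak n_1,e_1}(rh)\,dr .\tag{4.3}$$

**4.3.4. End of the proof.** Put $U_0=\exp\mathfrak h_{\ge1}$ and $U_+=\exp\mathfrak u_{\ge1}$. The right side of (4.3) is the integral of $\xi^{\mathfrak n_1,e_1}(uh)\psi_{e_1}(u)^{-1}$ over the adelic points of $(U_0\cap P_1)\backslash U_0$. By Lemma 4.2.2.1(1), this quotient equals $(U\cap P_1)\backslash U_+$.

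We have $U=U_+\exp\mathfrak u_{\le0}$, and $\psi_{e_1}=\psi_e$ on $U$. So (4.1), (4.2) and (4.3) combine to give
$$\xi^{\mathfrak u,e}(g)=\int_{(U\cap P_1)(\mathbb A)\backslash U(\mathbb A)}\xi^{\mathfrak n_1,e_1}(ug)\,\psi_e(u)^{-1}du .$$
By Lemma 4.2.2.1(2), the substitution $u\mapsto u_0u$ turns this integral into $A\xi_\circ(g)$. The latter converges absolutely, which justifies merging the iterated integrals. ∎

## 5. Proof of the Lapid–Mao conjecture

We compute the Whittaker function of the descent in two ways and compare the results.

### 5.1 Choice of data

**5.1.1.** Choose a factorizable section $f_s=\bigotimes_vf_{v,s}$ such that $\xi=\xi_f$ satisfies $\mathcal W_{\mathcal B\xi}(g)\neq0$ for some $g\in G(\mathbb A)$. This is possible by (D2). Take $S$ so large that all data are unramified outside $S$, that $f_{v,s}=f^\circ_{v,s}$ for $v\notin S$, and that we may assume $g\in G(F_S)$.

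Each $\tau_v$ is unitary and generic, so its exponents lie in $(-\frac12,\frac12)$. By (D2) and §2.3.1, there is a datum at $v$ and a point $z$ with $|\mathrm{Re}\,z|<\frac12$ such that $\tau_v=\tau_z$ and $\sigma_v$ is the generic summand of $\sigma_z$. So Theorem 3.1.1.1 applies at every place.

The functions $L^S(s,\tau\times\tau)$ and $L^S(s,\tau,\wedge^2)$ both have a pole of order $k$ at $s=1$. We mark their leading coefficients by a star. The quotient of these coefficients is $L^S(1,\tau,\mathrm{Sym}^2)$.

**5.1.2.** By (D3) and the unramified computation in Theorem 2.5.2.1, every $\varphi^\vee\in\bar\sigma$ unramified outside $S$ satisfies
$$\langle\mathcal BE(\mathbf f_s),\varphi^\vee\rangle=\frac{L^S(s+\frac12,\tau\times\tau)}{\Delta^S\,L^S(2s+1,\tau,\wedge^2)}\;Z_S(\mathcal W^\vee_{\varphi^\vee},f_{S,s}).\tag{5.1}$$
Here $Z_S$ is the integral over $N(F_S)\backslash G(F_S)$, and $1/\Delta^S$ is the volume of $\prod_{v\notin S}G(\mathcal O_v)$. By the Gindikin–Karpelev formula,
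$$M(s)f_s=\frac{L^S(2s,\tau,\wedge^2)}{L^S(2s+1,\tau,\wedge^2)}\;M_S(s)f_{S,s}\otimes\bigotimes_{v\notin S}f^\circ_{v,-s}.\tag{5.2}$$

**Lemma 5.1.2.1.** *We have $\prod_{v\in S}\kappa_v(s)=1$.*

*Proof.* Apply (5.1) to both sides of $E(\mathbf f_s)=E(M(s)\mathbf f_s)$, and use (5.2). For data with $Z_S\ne0$, this gives
$$\frac{Z_S(\mathcal W^\vee_{\varphi^\vee},M_S(s)f_{S,s})}{Z_S(\mathcal W^\vee_{\varphi^\vee},f_{S,s})}=\frac{L^S(s+\frac12,\tau\times\tau)}{L^S(\frac12-s,\tau\times\tau)}\cdot\frac{L^S(1-2s,\tau,\wedge^2)}{L^S(2s,\tau,\wedge^2)} .$$
By the global functional equations [Sh2], the right side equals
$$\prod_{v\in S}\frac{\gamma(s+\frac12,\tau_v\times\tau_v)}{\gamma(2s,\tau_v,\wedge^2)}.$$
Comparing with Theorem 2.5.2.1 proves the lemma. ∎

### 5.2 Proof of Theorem 1.1.4.1

**5.2.1.** By (2.1) and the uniqueness of Whittaker models, there is a constant $c$ such that
$$\mathcal W_\varphi(1)\,\mathcal W^\vee_{\varphi^\vee}(1)=c\,I_S(\varphi,\varphi^\vee)\tag{5.3}$$
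for all $\varphi$ and $\varphi^\vee$ unramified outside $S$. It remains to compute $c$. Put
$$\Theta=\prod_{v\in S}\mathrm{pr}_{\sigma_v}(Af_{v,1/2})(g_v).$$

**5.2.2. First computation.** The form $\mathcal B\xi$ is a $K$-finite vector of $\sigma$. So it is a finite sum $\sum_\varphi\langle\mathcal B\xi,\varphi^\vee\rangle\varphi$, taken over dual bases of the vectors unramified outside $S$.

The integrals $Z_S$ converge near $s=\frac12$, by (2.3) and Lemma 2.5.1.1. Multiply (5.1) by $(s-\frac12)^k$ and let $s\to\frac12$. Then apply (5.3) to translates of $\varphi$ and $\varphi^\vee$, and use (2.1) and (2.2). This gives
$$\mathcal W_{\mathcal B\xi}(g)=\sum_\varphi\langle\mathcal B\xi,\varphi^\vee\rangle\,\mathcal W_\varphi(g)=c\,\frac{L^{S,*}(1,\tau\times\tau)}{\Delta^S\,L^S(2,\tau,\wedge^2)}\;\Theta .\tag{5.4}$$

**5.2.3. Second computation.** We have
$$\lim_{s\to1/2}(s-\tfrac12)^kL^S(2s,\tau,\wedge^2)=2^{-k}L^{S,*}(1,\tau,\wedge^2).$$
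So Theorem 4.1.2.1, (D1), (5.2) and Lemma 2.5.1.1(3) give
$$\mathcal W_{\mathcal B\xi}(g)=2^{-k}\,\frac{L^{S,*}(1,\tau,\wedge^2)}{L^S(2,\tau,\wedge^2)}\prod_{v\in S}A(Mf_{v,1/2})(g_v).\tag{5.5}$$
By Theorem 3.1.1.1 and Lemma 5.1.2.1, the last product equals $\Theta$.

Since $\mathcal W_{\mathcal B\xi}(g)\ne0$, we have $\Theta\ne0$. Comparing (5.4) with (5.5) gives
$$c=2^{-k}\,\frac{\Delta^S}{L^S(1,\tau,\mathrm{Sym}^2)}.\qquad∎$$
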